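\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\def\R{\mathbb{R}}
\def\TT{\mathbb{T}}
\def\Om{\Omega}
\def\pa{\partial}
\def\tilde{\widetilde}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator*{\osc}{osc}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{pro}[theo]{Proposition}
\newtheorem{rem}[theo]{Remark}
\newenvironment{pf}[1][Proof]{\par\noindent{\bf #1.} }{\hfill$\Box$\par\medskip}

\begin{document}

\title{\bf Magnetic equilibria with prescribed topology and elliptic equations in periodic channels}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that, in a periodic channel bounded by two arbitrary smooth graphs, every smooth magnetic field with no null point can be carried by an area-preserving diffeomorphism to a smooth magnetostatic equilibrium. This equilibrium is unique and it minimizes the energy among all rearrangements of the flux function. The relaxation problem of Arnold and Moffatt thus has a positive answer in this class, with no smallness assumption on the field or on the walls. The proofs use the geometry of the streamlines to reach a semilinear elliptic equation whose nonlinearity is unknown, and a scale-invariant estimate on the direction of the field.
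\end{abstract}

{\small AMS 2020 Classification: 76W05; 76B03; 35J61; 35B45}

\section{Introduction and main results}

Let $\TT=\R/\mathbb{Z}$, let $g_0<g_1$ be two $C^\infty(\TT)$ functions, and let
$$\Om=\big\{(x,y)\in\TT\times\R,\ g_0(x)<y<g_1(x)\big\}$$
be the channel with walls $\Gamma_0=\{y=g_0(x)\}$ and $\Gamma_1=\{y=g_1(x)\}$. We consider vector fields $v=(v^1,v^2)$ which are tangent to the walls and solve
\begin{equation}\label{euler}
v\cdot\nabla v+\nabla p=0,\qquad \dv v=0\qquad\hbox{in }\Om.
\end{equation}
This system governs the steady flows of an ideal fluid. It also governs magnetostatic equilibria, $v$ being then the magnetic field and $-p$ the total pressure. In both cases we call the trajectories of $v$ streamlines.

Denote by $\mathcal D$ the group of $C^\infty$ diffeomorphisms of $\overline\Om$ which preserve the area, the orientation and each wall. In a perfectly conducting incompressible fluid, a magnetic field $v_0$ can only evolve into fields of the form $\Phi_*v_0=(D\Phi\,v_0)\circ\Phi^{-1}$ with $\Phi\in\mathcal D$. Such fields are said to be {\it equivalent} to $v_0$. The relaxation problem, which goes back to Arnold \cite{a} and Moffatt \cite{m}, asks whether the energy $\int_\Om|v|^2$ has a smooth minimizer among the fields equivalent to $v_0$, and whether one of these fields solves \eqref{euler}. The competing scenario, put forward in three dimensions by Parker \cite{p}, is that relaxation creates current sheets, across which the field is discontinuous.

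In this paper we settle the problem for the class $\mathcal V$ of all $C^\infty(\overline\Om)$ divergence-free fields which are tangent to the walls and do not vanish in $\overline\Om$. Our first result gives existence and uniqueness.

\begin{theo}\label{th1}
For every $v_0\in\mathcal V$, there is exactly one field $v$ which is equivalent to $v_0$ and solves \eqref{euler}. It belongs to $\mathcal V$ and its streamlines are graphs over $\TT$.
\end{theo}

The walls may have any amplitude, slope and curvature, and the streamlines of $v_0$ may be folded in an arbitrary way.

When the walls are flat, $v$ is a shear flow. The uniqueness part is then the smooth periodic case of the theorem of Hamel and Nadirashvili \cite{hn1}, according to which the steady flows in a strip that stay away from stagnation are shear flows. When the walls are curved, there is no explicit candidate. The closest earlier result is due to Constantin, Drivas and Ginsberg \cite{cdg}, who deformed a given steady flow into a steady flow of a nearby domain. Their theorem is perturbative, and the admissible size of the perturbation depends on the flow. For large data, Laurence and Stredulinsky \cite{ls1,ls2} constructed weak minimizers, following the work of Grad, Hu and Stevens \cite{ghs} on equations involving the distribution function of the unknown. Relaxation dynamics were studied by Brenier \cite{b} in a class of generalized solutions, and by Beekie, Friedlander and Vicol \cite{bfv}, who proved convergence near a uniform field. We know of no earlier result giving a smooth equilibrium for every $v_0\in\mathcal V$ in a channel with curved walls. The problem in which the vorticity, rather than the field, is transported is a different one; see \cite{cs} for its local theory.

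The second result identifies the equilibrium as the minimizer, in a class much larger than that of the equivalent fields. A stream function of $v$ is a function $u$ such that
\begin{equation}\label{stream}
v=(u_y,-u_x).
\end{equation}

\begin{theo}\label{th2}
Let $v\in\mathcal V$ solve \eqref{euler} and let $u$ be a stream function of $v$. There is $C>0$ such that
\begin{equation}\label{stab}
\int_\Om|\nabla\tilde u-\nabla u|^2\le C\Big(\int_\Om|\nabla\tilde u|^2-\int_\Om|\nabla u|^2\Big)
\end{equation}
for every $\tilde u\in H^1(\Om)$ having the same trace on $\pa\Om$ and the same distribution function as $u$.
\end{theo}

In particular, every minimizing sequence of fields equivalent to $v_0\in\mathcal V$ converges in $L^2(\Om)$ to the smooth field of Theorem \ref{th1}. No current sheet appears in the limit.

Let us comment on the assumptions. The absence of null points is not expected to be removable: the formal analysis of Hahm and Kulsrud \cite{hk} predicts a current sheet when $v_0$ vanishes along a line and the walls are slightly rippled. Obstructions in dimension three are proved in \cite{ep}. The assumption that the walls are graphs keeps the direction of $v$ in an angle smaller than $\pi$. We make no claim about more general doubly connected domains.

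\begin{rem}{\rm Theorem \ref{th1} extends to the smooth fields $(v_0,b_0)$ in $\Om\times\R$ which do not depend on the third variable $z$ and are such that $v_0\in\mathcal V$. Let $u_0$ be a stream function of $v_0$, and let $\bar b(u_0)$ be the time average of $b_0$ on each streamline of $v_0$. Integration along the streamlines (see Lemma \ref{lem1}) gives a smooth function $\zeta$ with $v_0\cdot\nabla\zeta=b_0-\bar b(u_0)$. If $v=\Phi_*v_0$ is the field of Theorem \ref{th1}, the volume-preserving map $(x,y,z)\mapsto(\Phi(x,y),z-\zeta(x,y))$ carries $(v_0,b_0)$ to the three-dimensional equilibrium $(v,\bar b(u_0\circ\Phi^{-1}))$.}
\end{rem}

Our starting point is the idea of \cite{hn1}. If there is no stagnation point, the streamlines foliate the domain, the system \eqref{euler} becomes a single equation $\Delta u=f(u)$, and $u$ can be compared with its translates. In \cite{hn1} this leads to a symmetry theorem which holds whatever $f$ is. Here we use the same reduction to construct solutions, and $f$ is one of the unknowns. Indeed, an equivalence class in $\mathcal V$ is determined by the period of its streamlines as a function of $u$, and Theorem \ref{th1} will be reduced to the following statement.

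\begin{theo}\label{th3}
Let $T\in C^\infty([0,1])$ be positive, with $\int_0^1T=|\Om|$. There are $f\in C^\infty([0,1])$ and $u\in C^\infty(\overline\Om)$ such that
\begin{equation}\label{pb}
\left\{\begin{array}{l}
\Delta u=f(u)\ \hbox{ and }\ u_y>0\ \hbox{ in }\overline\Om,\vspace{3pt}\\
u=0\hbox{ on }\Gamma_0,\quad u=1\hbox{ on }\Gamma_1,\vspace{3pt}\\
\big|\{u<c\}\big|=\int_0^cT\ \hbox{ for all }c\in[0,1].
\end{array}\right.
\end{equation}
\end{theo}

This theorem is proved by continuation from a flat channel. The difficulty is to show that no stagnation point or current sheet is created along the way, although no bound on $f$ is available beforehand. This is the content of the next proposition.

\begin{pro}\label{pro1}
Let $g_0,g_1$ and $T$ be as above, and let $K$ be an upper bound for
$$\|g_0\|_{C^4},\quad\|g_1\|_{C^4},\quad\|T\|_{C^3},\quad\max\frac1{g_1-g_0}\quad\hbox{and}\quad\max\frac1T.$$
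If $u\in C^{2,1/2}(\overline\Om)$ and $f\in C^{0,1/2}([0,1])$ solve \eqref{pb}, then $u$ and $f$ are of class $C^\infty$, and
$$\|u\|_{C^3(\overline\Om)}\le C,\qquad u_y\ge 1/C\ \hbox{ in }\overline\Om,$$
where $C$ depends only on $K$.
\end{pro}

The proof is based on the angle $\theta$ of $v$, which satisfies $\dv(|v|^2\nabla\theta)=0$. This equation was used for Liouville theorems in \cite{hn2,gxx}, and its compressible version appears in \cite{chwx}. Its natural energy is $\int|v|^2|\nabla\theta|^2$, which gives no information where $v$ is small. The main new step is a bound on the unweighted integral $\int|\nabla\theta|^2$, in Lemma \ref{lemH1}.

The paper has three more sections. In Section \ref{sec2} we study the streamlines and deduce Theorem \ref{th1} from Theorems \ref{th2} and \ref{th3}. Theorem \ref{th2} is proved in Section \ref{sec3}, and Proposition \ref{pro1} and Theorem \ref{th3} are proved in Section \ref{sec4}.

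\section{Proof of Theorem \ref{th1}, assuming Theorems \ref{th2} and \ref{th3}}\label{sec2}

Let $v\in\mathcal V$. The form $v^1dy-v^2dx$ is closed and its restriction to each wall is zero. It is therefore exact in $\overline\Om$, and $v$ has a stream function $u$ which is constant on each wall. Since $u$ has no critical point, its minimum and its maximum are distinct and are attained on the walls only. All our statements are unchanged when the fields are multiplied by a nonzero constant. We may thus assume that $v$ is {\it normalized}, that is,
$$u=0\hbox{ on }\Gamma_0,\qquad u=1\hbox{ on }\Gamma_1,\qquad 0<u<1\hbox{ in }\Om.$$
We write $\Gamma_c=\{u=c\}$ for $c\in[0,1]$, and $ds$ stands for the arclength.

\begin{lem}\label{lem1}
Let $v\in\mathcal V$ be normalized. Each $\Gamma_c$ is a single closed streamline. Its period $T(c)=\int_{\Gamma_c}|v|^{-1}ds$ is a smooth positive function of $c\in[0,1]$, and $|\{u<c\}|=\int_0^cT$. Moreover, there is a diffeomorphism $\Psi:\TT\times[0,1]\to\overline\Om$ such that
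$$u(\Psi(t,c))=c\quad\hbox{and}\quad\det D\Psi(t,c)=T(c).$$
\end{lem}

\begin{pf}
The function $u$ increases at unit rate along the trajectories of $\nabla u/|\nabla u|^2$. Each of them thus runs from $\Gamma_0$ to $\Gamma_1$ in time $1$, and their flow defines a diffeomorphism from $\Gamma_0\times[0,1]$ onto $\overline\Om$ which maps $\Gamma_0\times\{c\}$ onto $\Gamma_c$. Hence $\Gamma_c$ is a connected closed curve depending smoothly on $c$. The field $v$ is tangent to it and does not vanish, so that $\Gamma_c$ is a periodic orbit. The formula for $|\{u<c\}|$ is the coarea formula.

Let $c\mapsto\gamma(c)\in\Gamma_c$ be one of the above trajectories, and let $\Psi(t,c)$ be the image of $\gamma(c)$ by the flow of $v$ at time $tT(c)$. The map $\Psi$ is a smooth bijection with $\pa_t\Psi=T(c)\,v(\Psi)$. By \eqref{stream}, $\det D\Psi=T(c)\,\nabla u(\Psi)\cdot\pa_c\Psi=T(c)$.
\end{pf}

\begin{lem}\label{lem2}
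Two normalized fields $v_0,v\in\mathcal V$ are equivalent if and only if they have the same period function.
\end{lem}

\begin{pf}
Let $u_0$ and $u$ be their stream functions. For $\Phi\in\mathcal D$, the field $\Phi_*v_0$ has the stream function $u_0\circ\Phi^{-1}$, whose distribution function is that of $u_0$. Thus equivalent fields have the same period function. Conversely, assume that the period functions agree, and let $\Psi_0$ and $\Psi$ be given by Lemma \ref{lem1}. Then $\Phi=\Psi\circ\Psi_0^{-1}$ belongs to $\mathcal D$ and $u=u_0\circ\Phi^{-1}$.
\end{pf}

We now turn to the solutions of \eqref{euler}. Set
$$\theta_0=\max_{i=0,1}\ \max_\TT\,|\arctan g_i'|<\frac\pi2.$$

\begin{lem}\label{lem3}
A normalized field $v\in\mathcal V$ solves \eqref{euler} if and only if $\Delta u=f(u)$ for some $f\in C^\infty([0,1])$. In that case $v=|v|(\cos\theta,\sin\theta)$, where $\theta\in C^\infty(\overline\Om)$ satisfies
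\begin{equation}\label{eqtheta}
\dv(|v|^2\nabla\theta)=0\ \hbox{ in }\Om,\qquad\theta=\arctan g_i'\ \hbox{ on }\Gamma_i\quad(i=0,1).
\end{equation}
In particular, $|\theta|\le\theta_0$ and $u_y=|v|\cos\theta>0$ in $\overline\Om$.
\end{lem}

\begin{pf}
If $v$ solves \eqref{euler}, then $\Delta u$ is constant on each streamline. By Lemma \ref{lem1}, $\Delta u=f(u)$ with $f(c)=\Delta u(\gamma(c))$. Conversely, $v\cdot\nabla v=\nabla|v|^2/2-\Delta u\,\nabla u$, so the equation $\Delta u=f(u)$ gives \eqref{euler} with $p=F(u)-|v|^2/2$, where $F(c)=\int_0^cf$.

On both walls, $v$ is a positive multiple of $(1,g_i')$, because $0<u<1$ in $\Om$ and $\nabla u\neq0$. The angle $\theta$ therefore has a single-valued determination in $\overline\Om$ such that $\theta=\arctan g_0'$ on $\Gamma_0$, and then $\theta=\arctan g_1'+2k\pi$ on $\Gamma_1$ for some $k\in\mathbb Z$. Using $\dv v=0$ and then \eqref{euler}, we get
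\begin{equation}\label{conj}
|v|^2\nabla\theta=v^1\nabla v^2-v^2\nabla v^1=(-p_y,p_x).
\end{equation}
This gives the equation in \eqref{eqtheta}, and shows that the flux of $|v|^2\nabla\theta$ through each wall is zero.

Assume that $k\neq0$. There is then a nonempty open interval $I$ whose closure lies between $\theta(\Gamma_0)$ and $\theta(\Gamma_1)$. Take $\chi\in C^\infty(\R)$ with $\chi'>0$ in $I$ and $\chi'=0$ elsewhere. As $\chi(\theta)$ is constant on each wall, an integration by parts yields $\int_\Om\chi'(\theta)|v|^2|\nabla\theta|^2=0$. Thus $\nabla\theta=0$ wherever $\theta\in I$. This is impossible, since $\theta$ crosses $I$ along any path from $\Gamma_0$ to $\Gamma_1$. Hence $k=0$, and the maximum principle gives $|\theta|\le\theta_0$.
\end{pf}

\begin{pf}[End of the proof of Theorem \ref{th1}]
Let $v_0\in\mathcal V$ be normalized, with period function $T$. Let $u$ be given by Theorem \ref{th3} and define $v$ by \eqref{stream}. Then $v\in\mathcal V$ is normalized and has the period function $T$. It solves \eqref{euler} by Lemma \ref{lem3} and is equivalent to $v_0$ by Lemma \ref{lem2}. Its streamlines are graphs since $u_y>0$.

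If $\tilde v$ is another solution equivalent to $v_0$, then $\tilde v\in\mathcal V$, and its stream function $\tilde u$ has the same trace and the same distribution function as $u$. Theorem \ref{th2}, applied to $v$ and to $\tilde v$, shows that the two fields have the same energy. Then \eqref{stab} gives $\tilde v=v$.
\end{pf}

\section{Proof of Theorem \ref{th2}}\label{sec3}

We may assume that $v$ is normalized. By Lemma \ref{lem3}, $\Delta u=f(u)$ and $u_y>0$ in $\overline\Om$. We describe the streamlines by their height, as is customary for water waves \cite{cost}. Let $Q=\TT\times[0,1]$ and define $h$, $q$ and $w$ in $Q$ by
$$u(x,h(x,c))=c,\qquad q=h_x,\qquad w=h_c>0.$$
The gradient of $u$ at the point $(x,h(x,c))$ is
$$\xi(x,c)=(\xi^1,\xi^2)(x,c)=\Big(-\frac qw,\frac1w\Big).$$
In the variables $(x,c)$, the operators $\pa_x$ and $\pa_y$ become $\pa_x+\xi^1\pa_c$ and $\xi^2\pa_c$. The equation $\Delta u=f(u)$ is thus equivalent to
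\begin{equation}\label{hodo}
\mathcal E(h):=\Big(\frac{1+q^2}{2w^2}\Big)_c-\Big(\frac qw\Big)_x=f(c),\quad\hbox{that is,}\quad\pa_c\frac{|\xi|^2}2+\pa_x\xi^1=f(c).
\end{equation}

The function $\xi(x,c)$ is also the gradient, at the level $c$, of every vertical translate of $u$. We use this family of translates as a calibration. The device is classical in the calculus of variations; see \cite{aac} for its use with monotone solutions.

\begin{lem}\label{lem4}
If $\tilde u$ is as in Theorem \ref{th2}, then
\begin{equation}\label{calib}
\int_\Om|\nabla\tilde u|^2-\int_\Om|\nabla u|^2=\int_\Om\big|\nabla\tilde u-\xi(x,\tilde u)\big|^2.
\end{equation}
\end{lem}

\begin{pf}
Note that $0\le\tilde u\le1$ almost everywhere. Set $\Xi(x,c)=\int_0^c\xi(x,c')\,dc'$. Integrating \eqref{hodo} in $c$ gives
$$\pa_x\Xi^1(x,c)+\frac{|\xi(x,c)|^2}2=F(c)+\frac{|\xi(x,0)|^2}2.$$
By the chain rule, $\dv[\Xi(x,\tilde u)]=\xi(x,\tilde u)\cdot\nabla\tilde u+(\pa_x\Xi^1)(x,\tilde u)$. Therefore
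$$\frac{|\nabla\tilde u|^2}2-\frac{|\nabla\tilde u-\xi(x,\tilde u)|^2}2=\dv[\Xi(x,\tilde u)]-F(\tilde u)-\frac{|\xi(x,0)|^2}2.$$
The integral of the right-hand side over $\Om$ depends only on the trace and on the distribution function of $\tilde u$. It is thus the same for $\tilde u$ and for $u$. Since $\nabla u=\xi(x,u)$, we obtain \eqref{calib}.
\end{pf}

\begin{pf}[End of the proof of Theorem \ref{th2}]
Set $e=\tilde u-u$ and $R=|\nabla\tilde u-\xi(x,\tilde u)|$. Since $\xi$ is Lipschitz continuous, $|\nabla e|\le R+C|e|$. Since $e=0$ on $\Gamma_0$, Gronwall's lemma on almost every vertical segment gives $\|e\|_{L^2(\Om)}\le C\|R\|_{L^2(\Om)}$. Hence $\|\nabla e\|_{L^2(\Om)}\le C\|R\|_{L^2(\Om)}$, and \eqref{stab} follows from \eqref{calib}.
\end{pf}

\section{Proof of Proposition \ref{pro1} and Theorem \ref{th3}}\label{sec4}

Until the end of the proof of Proposition \ref{pro1}, $(u,f)$ is a solution of \eqref{pb} as in that proposition, and $C$ denotes constants depending only on $K$. We define $v$ by \eqref{stream} and $h,q,w$ as in Section \ref{sec3}, and we set
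$$\sigma=|v|,\qquad\ell=\ln\sigma,\qquad\theta=\arctan(v^2/v^1).$$
The computation \eqref{conj} only requires $v\in C^1$. Thus \eqref{eqtheta} holds in the weak sense and $|\theta|\le\theta_0$, where $\pi/2-\theta_0\ge1/C$. The map
$$\Lambda(x,c)=\big(x,(1-c)g_0(x)+c\,g_1(x)\big)$$
sends $Q$ onto $\overline\Om$, and the $C^4$ norms of $\Lambda$ and $\Lambda^{-1}$ are at most $C$. The constants in the Poincar\'e, trace and elliptic estimates used below are therefore controlled by $K$.

We first express $f$ in terms of $u$, by averaging the equation along the streamlines in the spirit of \cite{ghs,cdg}. Expanding the derivatives in \eqref{hodo} gives
\begin{equation}\label{expand}
-m(h)\,\mathcal E(h)=h_{cc}+S(h),
\end{equation}
where
$$m(h)=\frac{w^3}{1+q^2},\qquad S(h)=\frac{w^2h_{xx}-2qw\,h_{xc}}{1+q^2}.$$
Since $2wh_{xc}=(w^2)_x$, an integration by parts shows that
\begin{equation}\label{intS}
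\int_\TT S(h)\,dx=2\int_\TT\frac{w^2q_x}{(1+q^2)^2}\,dx=2\int_\TT\frac{w^2}{1+q^2}\,(\arctan q)_x\,dx.
\end{equation}
The last condition in \eqref{pb} means that $\int_\TT w\,dx=T(c)$. Integrating \eqref{expand} in $x$, we find that $f=f[h]$, where
\begin{equation}\label{deff}
f[h](c):=-\frac{T'(c)+\int_\TT S(h)\,dx}{\int_\TT m(h)\,dx}.
\end{equation}
Observe also that
\begin{equation}\label{dict}
\arctan q(x,c)=\theta(x,h(x,c))\quad\hbox{and}\quad\frac{\sqrt{1+q^2}}{w}(x,c)=\sigma(x,h(x,c)).
\end{equation}

\begin{lem}\label{lemreg}
The functions $u$ and $f$ are of class $C^\infty$. If $\|u\|_{C^2(\overline\Om)}\le L$ and $u_y\ge1/L$, then $\|u\|_{C^3(\overline\Om)}$ is bounded by a constant depending only on $K$ and $L$.
\end{lem}

\begin{pf}
Assume that $u\in C^{k,1/2}(\overline\Om)$ for some $k\ge2$. Then $h\in C^{k,1/2}$ and $\sigma\in C^{k-1,1/2}$, so Schauder theory applied to \eqref{eqtheta} gives $\theta\in C^{k,1/2}$. By \eqref{dict}, $(\arctan q)_x\in C^{k-1,1/2}$. Then \eqref{intS} and \eqref{deff} give $f\in C^{k-1,1/2}$, and the equation $\Delta u=f(u)$ gives $u\in C^{k+1,1/2}$. The first assertion follows by induction.

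Under the stated bounds, $\theta$ solves
\begin{equation}\label{drift}
\Delta\theta+2\nabla\ell\cdot\nabla\theta=0,
\end{equation}
with $\nabla\ell$ bounded in terms of $L$. Hence $\theta$ is bounded in $W^{2,4}(\Om)$, and thus in $C^{1,1/2}(\overline\Om)$. By \eqref{intS}--\eqref{dict}, $f$ is bounded in $C^{0,1/2}$, and so $u$ is bounded in $C^{2,1/2}$. One step of the previous argument, with $k=2$, bounds $u$ in $C^{3,1/2}$.
\end{pf}

\begin{lem}\label{lemL2}
There holds $\int_\Om\sigma^2\le C$.
\end{lem}

\begin{pf}
Set $A(c)=\int_0^cT$ and
$$\tilde u(x,y)=A^{-1}\Big(|\Om|\,\frac{y-g_0(x)}{g_1(x)-g_0(x)}\Big).$$
This function has the same trace as $u$, and $|\{\tilde u<c\}|=A(c)$. Since $|\nabla\tilde u|\le C$, the claim follows from \eqref{calib}.
\end{pf}

Introduce the unit vectors $\tau=v/\sigma=(\cos\theta,\sin\theta)$ and $\nu=\nabla u/\sigma=(-\sin\theta,\cos\theta)$. The subscripts $\tau$ and $\nu$ denote directional derivatives. We have $\dv\tau=\theta_\nu$ and $\dv\nu=-\theta_\tau$. The equations $\dv(\sigma\tau)=0$ and $\dv(\sigma\nu)=f(u)$ thus read
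\begin{equation}\label{CR}
\ell_\tau=-\theta_\nu,\qquad\ell_\nu=\theta_\tau+\frac{f(u)}\sigma.
\end{equation}
Since $\theta$ is single-valued, it follows that
\begin{equation}\label{fT}
\int_{\Gamma_c}\ell_\nu\,ds=f(c)\,T(c)\quad\hbox{for all }c\in[0,1].
\end{equation}

The next lemma is the main estimate. The derivative $f'$, on which we have no information, enters only through $\int_\Om f'(u)$. Because the distribution function of $u$ is prescribed, this integral can be integrated by parts.

\begin{lem}\label{lemH1}
There holds $\int_\Om\big(|\nabla\theta|^2+|\nabla\ell|^2\big)\le C$.
\end{lem}

\begin{pf}
Set $\delta=(\pi/2-\theta_0)/2$. For $\beta=\pm\delta$, the function
$$\varphi_\beta=\sigma\cos(\theta-\beta)=u_y\cos\beta-u_x\sin\beta$$
is positive in $\overline\Om$ and solves $\Delta\varphi_\beta=f'(u)\,\varphi_\beta$. Hence
$$\Delta\ln\varphi_\beta+|\nabla\ln\varphi_\beta|^2=f'(u).$$
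The outward normal is $\nu$ on $\Gamma_1$ and $-\nu$ on $\Gamma_0$. Integrating over $\Om$ and using the coarea formula, we get
\begin{equation}\label{ric}
\int_\Om|\nabla\ln\varphi_\beta|^2=\int_0^1f'T\,dc-\Big[\int_{\Gamma_c}(\ln\varphi_\beta)_\nu\,ds\Big]_{c=0}^{c=1}.
\end{equation}
By \eqref{CR},
$$(\ln\varphi_\beta)_\nu=\ell_\nu-\tan(\theta-\beta)\,\theta_\nu=\ell_\nu+\tan(\theta-\beta)\,\ell_\tau.$$
Let $\bar\ell$ be the mean of $\ell$ over $\Om$. By \eqref{fT} and an integration by parts along the closed curve $\Gamma_c$,
$$\int_{\Gamma_c}(\ln\varphi_\beta)_\nu\,ds=f(c)T(c)-\int_{\Gamma_c}\frac{(\ell-\bar\ell)\,\theta_\tau}{\cos^2(\theta-\beta)}\,ds.$$
We insert this in \eqref{ric} and integrate $f'T$ by parts. The boundary values of $fT$ cancel, and we are left with
\begin{equation}\label{key}
\int_\Om|\nabla\ln\varphi_\beta|^2=-\int_0^1fT'\,dc+\Big[\int_{\Gamma_c}\frac{(\ell-\bar\ell)\,\theta_\tau}{\cos^2(\theta-\beta)}\,ds\Big]_{c=0}^{c=1}.
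\end{equation}

Both terms on the right are at most linear in $\nabla\ell$. On the walls, $\theta_\tau$ is the curvature, so $|\theta_\tau|\le C$. Moreover $\cos(\theta-\beta)\ge\sin\delta$. By the trace and Poincar\'e inequalities, the last term in \eqref{key} is at most $C\|\nabla\ell\|_{L^2(\Om)}$. For the other term, \eqref{fT}, the coarea formula and Lemma \ref{lemL2} give
$$\int_0^1|fT'|\,dc\le C\int_0^1\!\!\int_{\Gamma_c}|\nabla\ell|\,ds\,dc=C\int_\Om\sigma|\nabla\ell|\le C\|\nabla\ell\|_{L^2(\Om)}.$$

Finally, $\nabla\ln\varphi_\beta=\nabla\ell-\tan(\theta-\beta)\nabla\theta$, while
$$\tan(\theta+\delta)-\tan(\theta-\delta)\ge2\delta\quad\hbox{and}\quad|\tan(\theta\pm\delta)|\le\cot\delta.$$
Hence $|\nabla\theta|+|\nabla\ell|\le C\big(|\nabla\ln\varphi_\delta|+|\nabla\ln\varphi_{-\delta}|\big)$. We conclude that
$$\|\nabla\theta\|_{L^2(\Om)}^2+\|\nabla\ell\|_{L^2(\Om)}^2\le C\|\nabla\ell\|_{L^2(\Om)},$$
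which proves the lemma.
\end{pf}

For $z\in\overline\Om$, set $B_{z,r}=\{z'\in\overline\Om,\ |z'-z|<r\}$. We fix $r_0\in(0,1/4)$ and $C_0\ge1$, depending only on $K$, with the following properties for $r\le r_0$. The set $B_{z,r}$ meets at most one wall, its area is at least $r^2/C_0$, and each of its points can be joined to $z$ by a path in $\overline\Om$ of length at most $C_0r$.

\begin{lem}\label{lemmod}
There is a nondecreasing function $\omega$, depending only on $K$, such that $\omega(r)\to0$ as $r\to0$ and $\osc_{B_{z,r}}\theta\le\omega(r)$ for all $z\in\overline\Om$ and $r\le r_0$.
\end{lem}

\begin{pf}
This is the Courant--Lebesgue argument. It is enough to consider $\hat\theta=\theta\circ\Lambda$ in $Q$, whose Dirichlet integral is at most $C$ by Lemma \ref{lemH1}. Let $z\in Q$ and $r<1/16$. For $\rho\in(r,\sqrt r)$, the circle with center $z$ and radius $\rho$ meets $Q$ along a connected set $J_\rho$, and
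$$\Big(\osc_{J_\rho}\hat\theta\Big)^2\le2\pi\rho\int_{J_\rho}|\nabla\hat\theta|^2ds.$$
Dividing by $\rho$ and integrating over $(r,\sqrt r)$, we find $\rho$ in this interval such that $\osc_{J_\rho}\hat\theta\le C|\ln r|^{-1/2}$. The boundary of the part of the disk lying in $Q$ consists of $J_\rho$ and possibly of a segment of $\pa Q$. On that segment the oscillation of $\hat\theta$ is at most $C\sqrt r$, by the boundary condition in \eqref{eqtheta}. The maximum principle for \eqref{drift} then bounds the oscillation of $\hat\theta$ in the disk by $C(|\ln r|^{-1/2}+\sqrt r)$.
\end{pf}

\begin{lem}\label{lemLip}
There holds $M:=\max_{\overline\Om}|\nabla v|\le C$.
\end{lem}

\begin{pf}
We may assume that $M>0$. Set $N=\max_{\overline\Om}\sigma|\nabla\theta|$ and $\Sigma=\max_{\overline\Om}\sigma$.

We first bound $M$ in terms of $N$. By \eqref{dict},
$$\frac{w^2}{1+q^2}\,\big|(\arctan q)_x\big|\le\frac{\sqrt{1+q^2}}{\sigma^2}\,|\nabla\theta|=m(h)\,\sigma|\nabla\theta|.$$
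By Jensen's inequality, $\int_\TT m(h)\,dx\ge T^3\cos^2\theta_0$. Thus \eqref{intS} and \eqref{deff} give $|f|\le C+2N$. Since $|\nabla v|^2=\sigma^2(|\nabla\ell|^2+|\nabla\theta|^2)$, it follows from \eqref{CR} that
\begin{equation}\label{MN}
M\le C(1+N).
\end{equation}

Next, let $z\in\overline\Om$ and $\rho\in(0,r_0]$, and set
$$r=\min\Big(\rho,\frac{\sigma(z)}{2C_0M}\Big).$$
As $|\nabla\sigma|\le M$, we have
\begin{equation}\label{local}
\sigma\ge\frac{\sigma(z)}2\quad\hbox{and}\quad|\nabla\ell|\le\frac{2M}{\sigma(z)}\le\frac1r\quad\hbox{in }B_{z,r}.
\end{equation}
Choose for a moment $\rho=r_0$ and $z$ such that $\sigma(z)=\Sigma$. Lemma \ref{lemL2} and \eqref{local} yield $\Sigma^2r^2\le C$, whence
\begin{equation}\label{Sigma}
\Sigma\le C(1+\sqrt M).
\end{equation}

We return to arbitrary $z$ and $\rho$. By \eqref{local}, after a dilation by $1/r$, equation \eqref{drift} has coefficients bounded by an absolute constant in a set of unit size. The interior and boundary $W^{2,4}$ estimates \cite[Theorems 9.11 and 9.13]{gt} and the embedding of $W^{2,4}$ into $C^1$ give
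$$|\nabla\theta(z)|\le C\Big(\frac1r\osc_{B_{z,r}}\theta+1\Big).$$
Here the interior estimate is applied to $\theta-\theta(z)$ if $z$ is at distance at least $r/8$ from the walls. Otherwise the boundary estimate is applied to $\theta-\arctan g_i'(x)$, which vanishes on the nearby wall $\Gamma_i$.

Since $\sigma(z)/r\le2C_0M+\Sigma/\rho$, Lemma \ref{lemmod} implies that
$$N\le C\,\omega(\rho)\Big(M+\frac\Sigma\rho\Big)+C\,\Sigma.$$
Together with \eqref{MN} and \eqref{Sigma}, this gives
$$M\le C_1\,\omega(\rho)\,M+\frac{C_1}\rho\,(1+\sqrt M),$$
where $C_1$ depends only on $K$. We choose $\rho$, depending only on $K$, so that $C_1\omega(\rho)\le1/2$. The bound on $M$ follows.
\end{pf}

\begin{pf}[End of the proof of Proposition \ref{pro1}]
Fix $c\in[0,1]$. The length of $\Gamma_c$ lies between $1$ and $1/\cos\theta_0$, and $\int_{\Gamma_c}\sigma^{-1}ds=T(c)$. Hence $1/C\le\sigma\le C$ at some point of $\Gamma_c$. Along the trajectory $\dot z=v(z)$ issued from this point,
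$$\Big|\frac d{dt}\ln\sigma(z(t))\Big|=|\sigma_\tau(z(t))|\le M,$$
and this trajectory covers $\Gamma_c$ in time $T(c)\le K$. By Lemma \ref{lemLip}, $1/C\le\sigma\le C$ on $\Gamma_c$, and therefore in $\overline\Om$. Thus $u_y=\sigma\cos\theta\ge1/C$ and $\|u\|_{C^2(\overline\Om)}\le C$. Lemma \ref{lemreg} completes the proof.
\end{pf}

\begin{pf}[Proof of Theorem \ref{th3}]
For $\mu\in[0,1]$, let $\Om^\mu$ be the channel with walls
$$g_0^\mu=\mu g_0,\qquad g_1^\mu=(1-\mu)|\Om|+\mu g_1.$$
All these channels have area $|\Om|$, and Proposition \ref{pro1} applies to them with the same $K$. Let $E$ be the set of those $\mu$ for which there is $h\in C^{2,1/2}(Q)$ such that $h_c>0$ in $Q$, $h(\cdot,0)=g_0^\mu$, $h(\cdot,1)=g_1^\mu$ and
$$\mathcal N(h):=h_{cc}+S(h)+f[h]\,m(h)=0.$$
The definition \eqref{deff} shows that, for every $h\in C^{2,1/2}(Q)$ with $h_c>0$,
\begin{equation}\label{meanN}
\int_\TT\mathcal N(h)\,dx=\int_\TT h_{cc}\,dx-T'(c).
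\end{equation}
If $h$ is as in the definition of $E$, the function $\int_\TT h_c\,dx-T$ is thus constant. Its integral over $[0,1]$ is $|\Om^\mu|-|\Om|=0$, so it vanishes. By \eqref{hodo} and \eqref{expand}, the function $u$ defined by $u(x,h(x,c))=c$ then solves \eqref{pb} in $\Om^\mu$ with $f=f[h]$. In view of Proposition \ref{pro1}, it suffices to show that $1\in E$.

The shear flow $h(x,c)=\int_0^cT$ shows that $0\in E$. By Proposition \ref{pro1}, the solutions $h$ are bounded in $C^3(Q)$ and satisfy $h_c\ge1/C$, uniformly in $\mu\in E$. Hence $E$ is closed.

Let us prove that $E$ is relatively open in $[0,1]$. Let $X$ be the space of functions in $C^{2,1/2}(Q)$ which vanish on $\pa Q$. The map
$$(\mu,\eta)\mapsto\mathcal N\big((1-c)g_0^\mu+c\,g_1^\mu+\eta\big)\in C^{0,1/2}(Q)$$
is of class $C^1$ on the open subset of $\R\times X$ where the argument of $\mathcal N$ has a positive derivative in $c$. By the implicit function theorem, we only need to check that $\mathcal N'(h):X\to C^{0,1/2}(Q)$ is an isomorphism whenever $h$ is a solution.

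Write $\mathcal N'(h)\eta=\mathcal L\eta+m(h)\,f'[h]\eta$. Here $\mathcal L$ is the linearization obtained with $f=f[h]$ frozen, and $f'[h]$ is the differential of the map \eqref{deff}. The operator $\mathcal L$ has no zeroth-order term, and its principal symbol
$$(k_1,k_2)\mapsto\frac{k_2^2+(qk_2-wk_1)^2}{1+q^2}$$
is positive definite. By the maximum principle and Schauder theory, $\mathcal L$ is an isomorphism from $X$ onto $C^{0,1/2}(Q)$. By \eqref{intS}, $\int_\TT S(h)\,dx$ has the form $\int_\TT a(\nabla h)\,\pa_x[b(\nabla h)]\,dx$ with smooth functions $a$ and $b$. After an integration by parts, its differential is
$$\eta\mapsto\int_\TT\Big(\big(Da(\nabla h)\cdot\nabla\eta\big)\,\pa_x[b(\nabla h)]-\big(Db(\nabla h)\cdot\nabla\eta\big)\,\pa_x[a(\nabla h)]\Big)dx,$$
which involves only the first derivatives of $\eta$. The same is true of the differential of $\int_\TT m(h)\,dx$. Therefore $\eta\mapsto m(h)\,f'[h]\eta$ is compact from $X$ to $C^{0,1/2}(Q)$, and $\mathcal N'(h)$ is a Fredholm operator of index zero.

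It remains to show that its kernel is trivial. Let $\eta\in X$ satisfy $\mathcal N'(h)\eta=0$. Differentiating \eqref{meanN} gives $\int_\TT\eta_{cc}\,dx=0$. Since $\eta=0$ on $\pa Q$, we deduce that
\begin{equation}\label{mean0}
\int_\TT\eta(x,c)\,dx=0\quad\hbox{for all }c\in[0,1].
\end{equation}
On the other hand, $\mathcal N(h)=-m(h)\big(\mathcal E(h)-f[h]\big)$ by \eqref{expand}, and
$$\mathcal E(h)=-\dv\big(DW(\nabla h)\big),\quad\hbox{where }W(q,w)=\frac{1+q^2}{2w}.$$
Since $\mathcal E(h)=f[h]$, the equation $\mathcal N'(h)\eta=0$ reads
$$-\dv\big(D^2W(\nabla h)\nabla\eta\big)=f'[h]\eta,$$
and the right-hand side depends on $c$ only. Multiplying by $\eta$ and using \eqref{mean0}, we obtain $\int_QD^2W(\nabla h)\nabla\eta\cdot\nabla\eta=0$. The matrix $D^2W$ is positive definite, because $W_{qq}=1/w>0$ and $\det D^2W=1/w^4>0$. Hence $\eta=0$.

Thus $E$ is nonempty, closed and relatively open in $[0,1]$. It follows that $1\in E$, and Theorem \ref{th3} is proved.
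\end{pf}

\end{document}
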